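\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\be}{\mathbf e}
\newcommand{\nT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\em #2}}

\begin{document}
\title[Boussinesq Equations with Horizontal Viscosity]{Uniqueness and Non-uniqueness for the 2D Boussinesq System With Horizontal Viscosity and Without Heat Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-dimensional non-diffusive Boussinesq system with horizontal viscosity has global weak solutions whenever the initial vorticity $\omega_0$ and temperature $\theta_0$ are square integrable. Larios, Lunasin and Titi proved uniqueness when $\|\omega_0\|_{L^q}=O(q^{1/2})$ and $\theta_0$ is bounded. We prove uniqueness under an Osgood condition which allows $\|\omega_0\|_{L^q}=O(q^2)$ and $\|\theta_0\|_{L^q}=O(q^{3/2})$.

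We also show that uniqueness is false in the class where existence is known. There are arbitrarily small data, with $\omega_0,\theta_0\in L^p$ for some $p>2$, from which two distinct weak solutions emanate. No external force is used, and both solutions are limits of smooth solutions.
\end{abstract}
\maketitle

\section{Introduction}
The non-diffusive Boussinesq system with horizontal viscosity $\nu>0$, on the periodic box $\nT^2=(\mathbb R/\mathbb Z)^2$, reads
\begin{subequations}\label{B}
\begin{align}
\partial_t\bu+\bu\cdot\nabla\bu&=\nu\partial_x^2\bu-\nabla p+\theta\be_2,\qquad \nabla\cdot\bu=0,\\
\partial_t\theta+\nabla\cdot(\bu\theta)&=0,\\
\bu(0)=\bu_0,\quad\theta(0)&=\theta_0 .
\end{align}
\end{subequations}
Here $z=(x,y)$ is the position, $\bu=(u,v)$ the velocity, $p$ the pressure and $\theta$ the temperature. The vorticity is $\omega=\partial_xv-\partial_yu$. As in \cite{LLT}, we call this problem $P^0_{\nu_x,0}$.

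With the full Laplacian in place of $\partial_x^2$, global regularity is due to Chae \cite{Chae} and to Hou and Li \cite{HL}, and Danchin and Paicu \cite{DP1} proved existence and uniqueness for $\bu_0,\theta_0\in L^2$. For \eqref{B} in the plane, Danchin and Paicu \cite{DP2} constructed global weak solutions for $\omega_0,\theta_0\in L^2$ and finite energy.\footnote{In the arXiv version of \cite{DP2} the word ``unique'' occurs in the statement of this result (Section 2.1). Its proof, and its description in the introduction of that paper, concern existence only.} They proved uniqueness if in addition $\theta_0\in L^\infty\cap H^s$ with $s>1/2$, and
\[
\|\omega_0\|_{\sqrt L}:=\sup_{q\ge2}\frac{\|\omega_0\|_{L^q}}{\sqrt{q-1}}<\infty .
\]
Larios, Lunasin and Titi \cite{LLT}, working on $\nT^2$, removed the assumption $\theta_0\in H^s$. Striated regularity was studied later in \cite{PZ}. When $\theta\equiv0$, the assumption $\bu_0\in H^1$ already gives uniqueness \cite{LZZ}, even within the energy class \cite{DW}. For the coupled system we know of no weakening of the hypotheses of \cite{LLT}. These results suggest asking whether every weak solution with $\omega_0,\theta_0\in L^2$ is unique.

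In Section \ref{s:uniq} we enlarge the uniqueness class. It suffices that
\begin{equation}\label{osgood}
\int_2^\infty\frac{dq}{\Lambda(q)}=\infty,\qquad\text{where}\quad\Lambda(q):=q+\|\omega_0\|_{L^q}^{1/2}+\|\theta_0\|_{L^q}^{2/3}.
\end{equation}
Thus $\omega_0$ may have singularities like $|\log|z||^2$, instead of $|\log|z||^{1/2}$, and $\theta_0$ may be unbounded, like $|\log|z||^{3/2}$. The reason is that $\partial_yu$ is the only large entry of $\nabla\bu$, so that trajectories separate at a rate comparable to $|\partial_yu\,\partial_xv|^{1/2}$. We keep the idea of \cite{LLT} of introducing a potential for the temperature and applying Yudovich's argument \cite{Y1,Y2}, but we replace the Laplacian by an anisotropic operator that depends on $q$. A similar gain of a square root is known for the Vlasov--Poisson system \cite{Miot,HM,Iac,CISS}.

In Section \ref{s:non} we answer the question above in the negative. The initial data consist of a sequence of stages which shrink to a point. In each stage a thin heavy layer and a thin light layer are held at rest by a smooth distribution of temperature, and each layer lies next to a fast horizontal jet. A localized vertical velocity moves the layers, but hardly moves the jets, because horizontal viscosity averages its effect on them. A small upward push therefore sends the heavy layer into its jet, which carries it away. The buoyancy left behind then gives an upward push to the next larger stage. A downward push propagates in the same way, through the light layers. The transit times are summable, so the cascade can start from infinitely small scales at $t=0$ with either sign.

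Non-uniqueness through a cascade from small to large scales has been obtained for other models, see \cite{Pal,CDP,HQSZ}. In particular, the idea that each unstable configuration excites the next larger one is present in \cite{HQSZ}. The mechanism used here is specific to horizontal viscosity.

A gap remains between our two theorems. For instance, we do not decide uniqueness for $\omega_0\in L^2$ and $\theta_0\in L^\infty$.

\section{Preliminaries}
All velocities and temperatures have zero average. Rescaling time and amplitudes, we take $\nu=1$. We write $\|\cdot\|_q$ for the $L^q$ norm. The vorticity satisfies
\[
\cL\omega=\partial_x\theta,\qquad \cL:=\partial_t+\bu\cdot\nabla-\partial_x^2,
\]
and $\Delta v=\partial_x\omega$. Smooth data give rise to unique global smooth solutions. This is proved in \cite[Section 2.3]{DP2} for $\mathbb R^2$, from an $H^s$ energy estimate and the bound $\nabla\bu\in L^2_t\sqrt L$. The proof is the same on $\nT^2$, where that bound is in \cite{LLT}. Smooth solutions satisfy, for $2\le q<\infty$,
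\begin{equation}\label{apriori}
\begin{gathered}
\|\theta(t)\|_q=\|\theta_0\|_q,\qquad \|\omega(t)\|_q^2\le\|\omega_0\|_q^2+qt\|\theta_0\|_q^2,\\
\int_0^t\|\partial_x\omega\|_2^2\,ds\le\|\omega_0\|_2^2+t\|\theta_0\|_2^2 ,
\end{gathered}
\end{equation}
see \cite{DP2,LLT}. We also use the standard inequalities
\begin{equation}\label{agmon}
\|f\|_q\le C\sqrt q\,\|f\|_{H^1},\qquad \int\sup_x|f|^2\,dy\le\|f\|_2^2+2\|f\|_2\|\partial_xf\|_2 ,
\end{equation}
and the second one with $x$ and $y$ exchanged.

The rest of this section is needed only in Section \ref{s:non}. There $u$ is even in $y$, while $v,\theta,\omega$ are odd, so we may work in the channel $\Omega=\nT\times(0,\frac12)$. Let $G$ denote the inverse of $-\Delta$ in $\Omega$ with Dirichlet conditions, and also its kernel. Then $u=\partial_yG\omega$ and $v=-\partial_xG\omega$. We set
\begin{gather*}
S(r)=\nT\times[r/2,4r],\qquad \cD f(t)=\int_0^te^{(t-s)\partial_x^2}f(s)\,ds,\\
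\|f\|_*=\int\sup_x|f|\,dy,\qquad \|f\|_\circ=\int\|f(\cdot,y)\|_{L^2_x}\,dy .
\end{gather*}
A \emph{band} is a set $\nT\times I$, with $I$ an interval.

Let $\bu$ be smooth. The operator $\cL$ obeys the maximum principle. It also has finite vertical speed of propagation: if the data and the source are supported in bands whose edges move outward with speed at least $\sup_x|v|$, then so is the solution $f$. (Integrate $f\cL f$ over the complement of the bands.) Finally, suppose that $\cL f=\partial_xg$ on $[0,T']$, where $T'\le T\le1$, that $f(0)=0$, and that $f$ is supported in bands of total width $b$. The energy inequality and \eqref{agmon} give
\begin{equation}\label{energy}
\|f(t)\|_\circ\le (bT)^{1/2}\sup_s\|g\|_2,\qquad \int_0^{T'}\|f\|_*\,dt\le Cb^{1/2}T^{5/4}\sup_s\|g\|_2 .
\end{equation}
The next two lemmas are proved in the appendix. Their constants are absolute.

\begin{lemma}\label{l:green}
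Let $r\le1/16$, $z\in\Omega$, $z'\in S(r)$ and $d=|z-z'|$. Then $G=G(z,z')$ satisfies
\begin{gather}
0\le G\le C\log\Big(1+\frac{yr}{d^2}\Big),\qquad \int G\,dx'\le y',\label{G1}\\
G\le C\frac yr\log\Big(1+\frac{r^2}{|x-x'|^2}\Big),\label{G2}\\
\int|\partial_yG|\,dx'\le C,\qquad \int|\nabla_{z'}G|\,dx'\le C\frac yr\log\Big(2+\frac r{|y-y'|}\Big).\label{G3}
\end{gather}
If $d+r\le c$, then $G\ge c\,yr/(d^2+yr)$.
\end{lemma}

\begin{lemma}\label{l:duh}
Let $0<T'\le T\le1$ and $r\le1/16$. Put
\[
\rho(y)=y+T^{-1/4}y^{3/2},\qquad \lambda=1+T^{-1/4}r^{1/2},\qquad \tn F=\int_0^{T'}\sup_\Omega\frac{|F|}{\rho}\,dt .
\]
If $f$ is supported in $S(r)$ and $A=\int_0^{T'}\|f\|_\circ\,dt$, then
\begin{align}
\tn{\cD\partial_x^2Gf}&\le Cr^{-1/2}A,\label{D1}\\
\tn{\cD\partial_xG\nabla f}+r^{-1}\tn{\cD\partial_xGf}&\le CT^{1/4}(r\lambda)^{-1}A\le CT^{1/2}r^{-3/2}A,\label{D2}\\
\tn{\cD G\partial_yf}&\le Cr^{-1}A.\label{D3}
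\end{align}
\end{lemma}

\section{Uniqueness Results for the Non-diffusive Boussinesq Equations with Horizontal Viscosity ($P^0_{\nu_x,0}$)}\label{s:uniq}

We use the weak solutions of \cite[Definition 4.2]{LLT}. The conditions on time derivatives listed there follow from the equations.

\begin{definition}[Weak solution]\label{d:weak}
Let $\omega_0,\theta_0\in L^2$. A \emph{weak solution} on $[0,T]$ is a distributional solution $(\bu,\theta)$ of \eqref{B} with $\omega,\theta\in C_w([0,T];L^2)$ and $v\in L^2([0,T];H^2)$.
\end{definition}

Since $\bu\in L^\infty_tH^1$, the temperature of any weak solution is renormalized \cite{DL}. Hence $\|\theta(t)\|_q=\|\theta_0\|_q$ for all $q$. The result to be improved is the following.

\begin{theorem}[Larios, Lunasin and Titi, {\cite[Theorems 4.4 and 4.5]{LLT}}]
If $\omega_0,\theta_0\in L^2$, there is a weak solution on every interval $[0,T]$. If $\omega_0\in\sqrt L$ and $\theta_0\in L^\infty$, there is exactly one with $\omega\in L^\infty_t\sqrt L$ and $\theta\in L^\infty_tL^\infty$.
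\end{theorem}

\begin{theorem}[Uniqueness]\label{t:uniq}
Let $\omega_0,\theta_0$ belong to $L^q$ for all $q<\infty$ and satisfy \eqref{osgood}. Then $P^0_{\nu_x,0}$ has exactly one weak solution on every interval $[0,T]$. In particular, this holds if $\|\omega_0\|_q=O(q^2)$ and $\|\theta_0\|_q=O(q^{3/2})$.
\end{theorem}

\begin{proof}
Mollifying the data and passing to the limit in \eqref{apriori}, we obtain a weak solution $(\bu,\theta)$ with $\|\omega(t)\|_q\le C\Lambda(q)^2$ for all $q\ge2$. Let $(\bar\bu,\bar\theta)$ be any weak solution with the same data. Constants in this proof may depend on $T$ and on the two solutions, but not on $q$.

\step1{The entries of $\nabla\bu$.}
We have $(\partial_t-\partial_x^2)v=\partial_xF$, where $F=\Delta^{-1}(\partial_x\theta-\nabla\cdot(\bu\omega))$ is bounded in $W^{1,4}\subset C^{1/2}$. Therefore
\[
\|\partial_xv(t)\|_\infty\le Ct^{-1/2}\|v_0\|_\infty+C\int_0^t(t-s)^{-3/4}\|F(s)\|_{C^{1/2}}\,ds\le Ct^{-1/2},
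\]
and $g:=1+\|\partial_xv\|_\infty+\|v\|_{H^2}$ is integrable on $(0,T)$. Write $\Lambda=\Lambda(q)$. From $\partial_xu=-\partial_yv$, $\partial_yu=\partial_xv-\omega$ and \eqref{agmon},
\begin{equation}\label{entries}
\|\partial_xu\|_q+\Lambda\|\partial_xv\|_q+\Lambda^{-1}\|\partial_yu\|_q\le C\Lambda g .
\end{equation}

\step2{The difference of the velocities.}
Let $\bw=(w_1,w_2)=\bu-\bar\bu$ and $\sigma=\theta-\bar\theta$. Then $\bw\in L^\infty_tH^1$, $\sigma\in L^\infty_tL^2$ and $\partial_t\bw,\partial_t\sigma\in L^\infty_tH^{-1}$, which justifies the energy identities below. Incompressibility gives $\|\nabla w_2\|_2=\|\partial_x\bw\|_2$.

In $\int(\bw\cdot\nabla\bu)\cdot\bw$, the term $\int w_1^2\partial_xu$ equals $-2\int uw_1\partial_xw_1$, and $u$ is bounded. The other terms are at most $C\|\nabla\bu\|_2\|w_2\bw\|_2$. By \eqref{agmon}, applied in $x$ to $\bw$ and in $y$ to $w_2$,
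\[
\|w_2\bw\|_2\le\|\bw\|_2^2+2\|\bw\|_2\|\partial_x\bw\|_2 .
\]
Since also $|\int\sigma w_2|\le\|\sigma\|_{\dot H^{-1}}\|\partial_x\bw\|_2$, we obtain
\begin{equation}\label{west}
\frac d{dt}\|\bw\|_2^2+\|\partial_x\bw\|_2^2\le C\|\bw\|_2^2+C\|\sigma\|_{\dot H^{-1}}^2 .
\end{equation}

\step3{An anisotropic potential for the temperature.}
Fix $q\ge4$ such that $\Lambda\le q^2$. Let $\xi$ be the mean-zero solution of
\[
(\partial_x^2+\Lambda^{-2}\partial_y^2)\xi=\sigma ,
\]
and put $a=\partial_x\xi$, $b=\Lambda^{-1}\partial_y\xi$ and $E=\|a\|_2^2+\|b\|_2^2$. By Fourier series,
\[
\|\sigma\|_{\dot H^{-1}}^2\le E\le\Lambda^2\|\sigma\|_{\dot H^{-1}}^2,\qquad \|\xi\|_{H^2}\le C\Lambda^2 .
\]
Testing $\partial_t\sigma+\nabla\cdot(\bu\sigma)=-\nabla\cdot(\bw\bar\theta)$ with $-\xi$ and integrating by parts gives
\[
\frac12\frac{dE}{dt}=\int\Big(\partial_xu\,(a^2-b^2)+(\Lambda\partial_xv+\Lambda^{-1}\partial_yu)\,ab\Big)-\int\bar\theta\,(w_1a+\Lambda w_2b).
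\]
Let $Z=E+\Lambda\|\bw\|_2^2$, and note that $\Lambda^{1/q}\le C$. By \eqref{entries} and interpolation, the first integral is at most
\[
C\Lambda g\,E^{1-2/q}\|a^2+b^2\|_2^{2/q}\le C\Lambda g\,Z^{1-2/q}.
\]
Since $\|\bar\theta\|_q\le\Lambda^{3/2}$ and $\|w_2\|_4\le C\|\partial_x\bw\|_2$, we have
\begin{align*}
\Big|\int\bar\theta w_1a\Big|&\le\Lambda^{3/2}\|\bw\|_2^{1-4/q}\|\bw\|_4^{4/q}E^{1/2}\le C\Lambda Z^{1-2/q},\\
\Lambda\Big|\int\bar\theta w_2b\Big|&\le C\Lambda\|\partial_x\bw\|_2E^{1/2}\le\frac\Lambda2\|\partial_x\bw\|_2^2+C\Lambda E .
\end{align*}
Adding $\Lambda$ times \eqref{west} yields $Z'\le C\Lambda g\,(Z+Z^{1-2/q})$. Consequently
\begin{equation}\label{Zest}
\frac d{dt}\log(Z+e^{-2q})\le C\Lambda g .
\end{equation}

\step4{Summation over $q$.}
The function $D=\|\bw\|_2^2+\|\sigma\|_{\dot H^{-1}}^2$ is continuous, $D(0)=0$, and $D\le Z\le\Lambda^2D$. Suppose that $D\not\equiv0$. For large $n$, let $s_n$ be the first time at which $D=\exp(-2^n)$. If $\Lambda(2^n)\le4^n$, then \eqref{Zest} with $q=2^n$ gives
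\[
C\Lambda(q)\int_{s_{n+1}}^{s_n}g\,dt\ge q-\log(2q^4)\ge\frac q2 .
\]
Since $\Lambda$ is non-decreasing, \eqref{osgood} means that $\sum_n2^n/\Lambda(2^n)=\infty$. The terms with $\Lambda(2^n)>4^n$ have a finite sum. Hence $\int_0^Tg\,dt=\infty$, a contradiction.
\end{proof}

\section{Non-uniqueness of Weak Solutions of $P^0_{\nu_x,0}$}\label{s:non}

\begin{theorem}[Non-uniqueness]\label{t:non}
There exist data $\bu_0=(U(y),0)$ and $\theta_0$, smooth away from the line $y=0$, with the following properties.
\begin{enumerate}
\item $\omega_0,\theta_0\in L^p$ for all $p<89/44$, and $\|\omega_0\|_2+\|\theta_0\|_2$ is as small as we please.
\item There are two global weak solutions $(\bu^\pm,\theta^\pm)$ with these data, and times $t_k\downarrow0$, such that $\theta^+(t_k)\ne\theta^-(t_k)$ for all $k$.
\item Each of them is a limit of smooth solutions of \eqref{B} whose data converge to $(\bu_0,\theta_0)$ strongly in $H^1\times L^2$.
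\end{enumerate}
\end{theorem}

We first describe the data. Let $R$ be a large absolute constant, and let $k_0$ be large depending on $R$. From now on $c$ and $C$ denote absolute constants, while $c_R$ and $C_R$ may depend on $R$. No constant depends on $k_0$ or on the indices $j,k,N$ below. For $j\ge k_0$ put
\begin{gather*}
h_j=R^{-j},\qquad r_j=h_j^{36},\qquad m_j=h_j^9,\qquad \tau_j=h_j^8,\\
\epsilon_j=m_jr_j\tau_j=h_j^{53},\qquad t_j=R^{82}\tau_j,\qquad S_j=S(r_j).
\end{gather*}
Stage $j$ will have size $r_j$ and layers of thickness $\epsilon_j$. Removing one of its layers creates a velocity of order $m_jr_j$.

Fix an even function $\phi\in C_c^\infty(-1,1)$ with $\phi\ge0$ and $\int\phi=1$, and let $\phi_\epsilon=\epsilon^{-1}\phi(\cdot/\epsilon)$. Let $\Psi(s)=\pi^{-1}\sin(\pi s)\mathbf 1_{[1,3]}(s)$, and define
\[
V_j=m_jr_j\,\phi(x/r_j)\,\big(\Psi(\cdot/r_j)*\phi_{\epsilon_j}\big)(y),\qquad \theta_j^0=-\Delta V_j .
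\]
Since $\Psi''=-\delta_1+\delta_3-\pi^2\Psi$, the function $\theta_j^0$ is the sum of three parts:
\begin{align*}
&\text{the \emph{bottom layer}}&&m_j\phi(x/r_j)\,\phi_{\epsilon_j}(y-r_j),\\
&\text{the \emph{top layer}}&&-m_j\phi(x/r_j)\,\phi_{\epsilon_j}(y-3r_j),\\
&\text{the \emph{anchor}}&&m_jr_j^{-1}(\pi^2\phi-\phi'')(x/r_j)\,\big(\Psi(\cdot/r_j)*\phi_{\epsilon_j}\big)(y).
\end{align*}
Each layer has mass (that is, $L^1$ norm) $m_jr_j$, and amplitude at most $Ch_j^{-44}$. Hence $\|\theta_j^0\|_p^p\le C^ph_j^{89-44p}$.

Next choose smooth functions $0\le\chi_j\le1$, equal to $1$ on $[2,4]$ and supported in $[2-j^{-7},5]$, with $|\chi_j'|\le Cj^7$ and $|\chi_j''|\le Cj^{14}$. The two \emph{jets} of stage $j$ are given by
\[
U_j(y)=(-1)^jj^6\frac{r_j}{\tau_j}\Big[\chi_j\Big(\frac{y-3r_j}{\epsilon_j}\Big)-\chi_j\Big(\frac{r_j-y}{\epsilon_j}\Big)\Big].
\]
They have total width at most $8\epsilon_j$ and do not meet the support of $V_j$. Moreover $\int U_j=0$, and $|U_j^{(n)}|\le Cj^{20}h_j^{28-53n}$ for $n\le2$. We take
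\[
U=\sum_{j\ge k_0}U_j,\qquad \theta_0=\sum_{j\ge k_0}\theta_j^0,
\]
extended to $\nT^2$ as an even and an odd function of $y$, respectively. The bounds above give assertion (1) of the theorem.

For $N>k_0$, let $(\bu^{N,+},\theta^{N,+})$ be the smooth solution whose data consist of the stages $k_0\le j\le N$, \emph{with the top layer of stage $N$ deleted}. Define $(\bu^{N,-},\theta^{N,-})$ by deleting the bottom layer instead. In the next two lemmas we consider one of these solutions and drop the superscripts. Sums run over $k_0\le j\le N$, and $U$ denotes the truncated sum.

We write $\theta=\sum\theta_j$ and $\theta_j=\theta_j^{\rm b}+\theta_j^{\rm t}+\theta_j^{\rm a}$, where the bottom layer, the top layer and the anchor are each transported by the flow. A \emph{particle} of one of these parts is a trajectory $(X(t),Y(t))$ starting in its support.

The trajectory of the origin has the form $(x_0(t),0)$. We replace $x$ by $x-x_0(t)$ and $u$ by $u-\dot x_0$, so that $u(t,0,0)=0$. This leaves the equations for $\omega$ and $\theta$ unchanged, and $u$ differs from $\partial_yG\omega$ by a function of $t$. Finally, let
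\[
\Phi_j(t)=G\big(\theta_j(t)-\theta_j^0\big).
\]
The first lemma shows that, up to time $t_k$, the layers of stages $j\ge k$ move essentially by $\dot X=U(Y)$ and $\dot Y=\sum_{j\ge k}\Phi_j$.

\begin{lemma}[The velocity up to time $t_k$]\label{l:vel}
Let $k_0\le k<N$. Put $\Phi=\sum_{j\ge k}\Phi_j$, $\delta=h_k^{1/5}$ and $Q=\{|x|\le k^7r_k,\ 0\le y\le4r_k\}$. The following hold on $[0,t_k]$.
\begin{enumerate}
\item[(i)] Each $\theta_j$ is supported in $S_j$, and $|\Phi|\le C_Rk\,m_ky$. The particles of stages $j\ge k$ stay in $Q$ and move vertically by at most $C_Rk\epsilon_k$.
\item[(ii)] $\int_0^{t_k}\sup_Q|\bu-U(y)\be_1|\,dt\le\delta r_k$. Along every layer particle of a stage $j\ge k$, we have $\int_0^{t_k}|v-\Phi|\,dt\le\delta\epsilon_k$.
\item[(iii)] The layer particles of a stage $j<k$ move vertically by at most $\epsilon_j/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h=h_k$ and $T=t_k$. The notation $A\lesssim B$ means $A\le C_R\max(j,k)^CB$, where $j$ is the stage under consideration, if there is one. Every bound that we sum over $j>k$ contains a positive power of $h_j$, so these factors are harmless. We use $\rho$ and $\tn{\cdot}$ from Lemma \ref{l:duh}, and let $\lambda_j$ be the value of $\lambda$ for $r=r_j$. Thus $\rho\le Cr_j\lambda_j$ on $S_j$, and $\lambda_j\le1+h^{-2}h_j^{18}$. In particular, $\lambda_j\le2$ for $j\ge k/9$.

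\step1{Splitting the vertical velocity.}
Let $\omega_j=\omega_j^\ell+\omega_j^{\rm a}+\omega_j^J$, where the three terms vanish at $t=0$ and solve
\[
\cL\omega_j^\ell=\partial_x(\theta_j^{\rm b}+\theta_j^{\rm t}),\qquad \cL\omega_j^{\rm a}=\partial_x\theta_j^{\rm a},\qquad \cL\omega_j^J=vU_j''.
\]
Since $\cL(\omega_j^J-U_j')=0$, we have $\omega=\sum(\omega_j-U_j')$ and $v=-\sum\partial_xG\omega_j$. Apply $-\partial_xG$ to the equation for $\omega_j$, use Duhamel's formula, and integrate by parts in time in the term containing $\theta_j$. Since $G\theta_j^0=V_j$, this gives
\begin{equation}\label{split}
v^\sharp:=v-\sum_j(1-e^{t\partial_x^2})V_j=\sum_j\big(\Phi_j+E_j^\theta+E_j^\omega\big),
\end{equation}
where
\[
E_j^\theta=\cD G\nabla\cdot(\bu\theta_j)-e^{t\partial_x^2}\Phi_j(0),\qquad E_j^\omega=\cD\partial_xG\big[\nabla\cdot(\bu\omega_j)-vU_j''\big].
\]
Here $\Phi_j(0)=0$ unless $j=N$. The function $(1-e^{t\partial_x^2})V_j$ vanishes unless $r_j-\epsilon_j\le y\le3r_j+\epsilon_j$. It is bounded by each of
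\begin{equation}\label{Vb}
Cm_j\big(\epsilon_j+\operatorname{dist}(y,\{r_j,3r_j\})\big)\qquad\text{and}\qquad Cm_jr_j\min(1,T/r_j^2)\lesssim h_j^{27}h^2 .
\end{equation}

Let $\Phi^*=\sum_{j\ge3k/4}\Phi_j$. We use a continuity argument. Assume that on $[0,T']\subset[0,T]$ each $\theta_j$ is supported in $S_j$, and that
\begin{equation}\label{boot}
\tn{v^\sharp-\Phi}\le h^{17.125},\qquad \tn{v^\sharp-\Phi^*}\le h^{17.5}.
\end{equation}
We shall improve these assumptions strictly, which proves them for $T'=T$. Time integrals below are taken over $[0,T']$.

\step2{Supports.}
We have $\|\theta_j\|_1\le Cm_jr_j$ and $\|\theta_j\|_\infty\le Ch_j^{-44}$. From \eqref{G2} we get
\begin{equation}\label{Phib}
|\Phi_j|\le C_Rj\,m_jy,\qquad \Big\|\sup_y\frac{|\Phi_j|}y\Big\|_{L^2_x}\le Cm_jr_j^{1/2}=Ch_j^{27}.
\end{equation}
For the first bound, split the integral at $|x-x'|=r_jh_j^{20}$. Hence $|\Phi|\le C_Rk\,m_ky$, and
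\begin{equation}\label{gamma}
\gamma(t):=\sup_\Omega\frac{|v^\sharp|}\rho\qquad\text{satisfies}\qquad\int\gamma\,dt\le C_Rk\,h^{17}.
\end{equation}
If $j<k$, then $|\Phi|\le Cm_kr_k^2/r_j$ on $S_j$ by \eqref{G1}. Therefore
\[
\int\sup_{S_j}|v^\sharp|\,dt\le CR^{82}\epsilon_k\frac{r_k}{r_j}+Cr_j\lambda_jh^{17.125}\le\frac{\epsilon_j}{20},
\]
because $\epsilon_kr_k/r_j\le R^{-89}\epsilon_j$.

Combine these bounds with the first bound in \eqref{Vb}, Gr\"onwall's inequality and the finite vertical speed of propagation. We obtain (iii), the bound on vertical displacements in (i), and the following facts.
\begin{itemize}
\item All parts of $\theta_j$ and $\omega_j$ stay in the interior of $S_j$.
\item $\theta_j^{\rm b},\theta_j^{\rm t},\omega_j^\ell,\omega_j^J$ are supported in two bands of width $\lesssim r_j\max(h_j,h)^{17}$.
\item If $j<k$, then $U=0$ on the supports of $\theta_j$, $\omega_j^\ell$ and $\omega_j^{\rm a}$.
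\end{itemize}
The second bound in \eqref{Vb}, together with \eqref{gamma}, also gives
\begin{equation}\label{vb}
\int\sup_{S_j}|v|\,dt\lesssim h_j^{27}h^{10}\qquad(j\le k).
\end{equation}

\step3{The vorticity.}
The layers of stage $j$ have $L^2$ norm at most $Ch_j^{1/2}$, and the anchor at most $Ch_j^9$. Let $a_j=h_j^{18.5}\max(h_j,h)^{8.5}$, which equals $h_j^{27}$ for $j\le k$. By \eqref{energy} and Step 2,
\begin{equation}\label{om1}
\|\omega_j^\ell+\omega_j^{\rm a}\|_\circ\lesssim a_jh^4,\qquad \int\|\omega_j^\ell+\omega_j^{\rm a}\|_*\,dt\lesssim a_jh^{10}.
\end{equation}

To estimate $\omega_j^J$, let $f=\sup_y|\Phi^*|/y$ and $\beta=\cD f\ge0$. By \eqref{Phib} we have $\|f\|_{L^2_x}\le Ch^{20}$, so that $\|\beta\|_\infty+\|\partial_x\beta\|_\infty\le Ch^{20}$. Let $e(t)=\sup_\Omega|v^\sharp-\Phi^*|/\rho$. On the jets of stage $j$ we have $v=v^\sharp$, and hence $|v|\le Cr_j\lambda_j(f+e)$. The function
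\[
\bar\beta=\beta+\int_0^t\big(e+\|u\|_\infty\|\partial_x\beta\|_\infty\big)\,ds
\]
satisfies $\cL\bar\beta\ge f+e$. Also $\int\|u\|_\infty\,dt\le C\int\|\omega\|_*\,dt\le C$, by \eqref{G3}, \eqref{agmon} and \eqref{apriori}. Thus $\bar\beta\le Ch^{17.5}$ by \eqref{boot}. The maximum principle gives both $|\omega_j^J|\le Cr_j\lambda_j\|U_j''\|_\infty\bar\beta$ and $|\omega_j^J|\le2\|U_j'\|_\infty$. Therefore
\[
\|\omega_j^J\|_\infty\lesssim h_j^{-25}\min\big(1,\ \lambda_jh^{17.5}h_j^{-17}\big).
\]
Multiply by the width of the support, using $\min(1,s)\le s^{1/2}$ when $j>k$. We get
\begin{equation}\label{om2}
\|\omega_j^J\|_*\lesssim h_j^{11}\lambda_jh^{17.5}\quad(j\le k),\qquad \|\omega_j^J\|_*\lesssim h_j^{2.5}h^{25.75}\quad(j>k).
\end{equation}

\step4{The horizontal velocity, and the stages $j<k$.}
Let $\mu_j(t)=\sum_i\min(1,r_j/r_i)\|\omega_i\|_*$, which is non-increasing in $j$. For $j\le k$, \eqref{om1} and \eqref{om2} give
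\[
\int\mu_j\,dt\lesssim h_j^{27}h^{10}+h_j^{11}\lambda_jh^{25.5}+h^{36.25}.
\]
Hence
\begin{equation}\label{mub}
\int\mu_j\,dt\lesssim h_j^{27}h^{9.25}\quad(j\le k),\qquad \int\mu_j\,dt\lesssim h_j^{27}h^{10}\quad(j<3k/4).
\end{equation}

We have $u-U=\sum_i\big[\partial_yG\omega_i(z)-\partial_yG\omega_i(0)\big]$. By \eqref{G3}, $|\partial_yG\omega_i|\le C\|\omega_i\|_*$. The even extension of $\partial_yG\omega_i$ is harmonic for $|y|<r_i/2$, so its gradient is at most $C\|\omega_i\|_*/r_i$ for $y\le r_i/4$. It follows that, for $y\le4r_j$,
\begin{equation}\label{U1}
|u-U|\le C\mu_j\,(1+|x|/r_j),
\end{equation}
and that $u-U$ oscillates by at most $C\mu_j$ on each vertical segment $\{x\}\times[0,4r_j]$. By incompressibility, the average of $u-U$ over this segment has $x$-derivative $-v(x,4r_j)/(4r_j)$, which is bounded by $C\lambda_j\gamma$. So we also have, for $y\le4r_j$,
\begin{equation}\label{U2}
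|u-U|\le C(\mu_j+\lambda_j\gamma).
\end{equation}

Let $j<k$. The particles of stage $j$ do not meet the jets, and $\int\mu_j/r_j\,dt\lesssim h^{1/4}$. By \eqref{U1} they stay in $|x|\le2r_j$, and $|u|\le C\mu_j$ on the support of $\theta_j$. Next, $\partial_t\Phi_j=-G\nabla\cdot(\bu\theta_j)$, while \eqref{G3} and Step 2 give
\[
\int|\nabla_{z'}G|\,|\theta_j|\,dz'\lesssim\frac{m_j}{r_j}\,y=h_j^{-27}y .
\]
By \eqref{vb} and \eqref{mub}, the quantity $\int\sup_\Omega|\partial_t\Phi_j|/y\,dt$ is $\lesssim h^{9.25}$ for $j<k$, and $\lesssim h^{10}$ for $j<3k/4$. Since $E_j^\theta=-\cD\partial_t\Phi_j$, we conclude that
\begin{equation}\label{outer}
\tn{\Phi_j}\lesssim h^{17.25}\quad(j<k),\qquad \tn{\Phi_j}+\tn{E_j^\theta}\lesssim h^{18}\quad(j<3k/4).
\end{equation}

\step5{The remaining terms in \eqref{split}.}
For every $j$ we have $\int\|vU_j''\|_\circ\,dt\lesssim h_j^{-25}r_j\lambda_jh^{17}$. By \eqref{D2}, this term contributes $\lesssim h_j^{11}h^{19}$ to $\tn{E_j^\omega}$.

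Let $j<3k/4$. Then $\|\omega_j\|_\circ\lesssim h_j^{27}h^4$ by \eqref{om1} and \eqref{om2}. By \eqref{U2} we may write $u=U+u'+u''$ on $S_j$, with $|u'|\le C\mu_j$ and $|u''|\le C\lambda_j\gamma$. Recall that $U\omega_j=U\omega_j^J$. The contributions to $\tn{E_j^\omega}$ are, up to factors allowed by $\lesssim$,
\begin{align*}
&u'\omega_j\text{ and }v\omega_j,\text{ by \eqref{D2}:}&&h^4h_j^{-54}\cdot h_j^{27}h^4\cdot h_j^{27}h^{10}=h^{18},\\
&u''\omega_j,\text{ by \eqref{D1}:}&&h_j^{-18}\cdot h_j^{27}h^4\cdot h^{15}\le h^{19},\\
&U\omega_j^J,\text{ by \eqref{D1}:}&&h_j^{-18}\cdot h_j^{11}h^{15.5}\cdot h_j^{28}h^8\le h^{23}.
\end{align*}

Now let $j\ge3k/4$. From \eqref{U2}, \eqref{mub} and \eqref{gamma}, and from $|V_j|\le Cm_jr_j$,
\[
\int\sup_{S_j}|u|\,dt\lesssim h^{17},\qquad \int\sup_{S_j}|v|\,dt\lesssim r_jh^{14}.
\]
Also $\|\omega_j^J\|_2\le2\|U_j'\|_2\lesssim h_j^{3/2}$, so that
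\[
\|\omega_j\|_\circ\lesssim r_j^{1/2}\big(h_j^{1/2}h^4+h_j^{3/2}\big),\qquad \|\theta_j\|_\circ\le Cr_j^{1/2}.
\]
By \eqref{D1}, the term $u\omega_j$ contributes $\lesssim h^{17}(h_j^{1/2}h^4+h_j^{3/2})$, and the sum of this over $j\ge3k/4$ is $\lesssim h^{18}$. By \eqref{D2} and \eqref{D3}, each of $v\omega_j$, $u\theta_j$ and $v\theta_j$ contributes $\lesssim r_j^{1/2}h^{14}$, with sum $\lesssim h^{27}$. Lastly, $|e^{t\partial_x^2}\Phi_N(0)|\le Ct^{-1/4}h^{27}y$ by \eqref{Phib}.

\step6{Conclusion.}
Step 5 and \eqref{outer} give
\[
\tn{v^\sharp-\Phi^*}\lesssim h^{18},\qquad \tn{v^\sharp-\Phi}\lesssim h^{17.25}.
\]
For large $k_0$ this improves \eqref{boot}. The assumption on the supports was improved in Step 2. Hence all the estimates hold with $T'=T$.

We have $\int\mu_k\,dt\lesssim h^{1/4}r_k$, and $|U|\le k^6r_k/\tau_k$ for $y\le4r_k$. So \eqref{U1} shows that the particles of stages $j\ge k$ stay in $|x|\le C_Rk^6r_k$, which completes (i). It also gives $\int\sup_Q|u-U|\,dt\lesssim h^{1/4}r_k$, while $\int\sup_Q|v|\,dt\lesssim\epsilon_k$. Along a layer particle, the first bound in \eqref{Vb} yields
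\[
\int|v-\Phi|\,dt\lesssim r_kh^{17.25}+Tm_k\epsilon_k\lesssim h^{1/4}\epsilon_k .
\]
This proves (ii).
\end{proof}

\begin{lemma}[The cascade]\label{l:casc}
Let $L=R^{100}$ and $k_0\le k<N$. The solution $(\bu^{N,+},\theta^{N,+})$ has the following properties.
\begin{enumerate}
\item[(a)] At time $t_k$, all particles of the top layer of stage $k$ satisfy $(-1)^kX\ge Lr_k/2$.
\item[(b)] Up to time $t_k$, no particle of the bottom layer of stage $k$ descends by more than $\epsilon_k/2$.
\end{enumerate}
The same holds for $(\bu^{N,-},\theta^{N,-})$, with top and bottom, up and down, and left and right exchanged.
\end{lemma}

\begin{proof}
The two cases have the same proof, with the signs of $\Phi$ and $U$ reversed, so we treat the first. We use downward induction on $k$. Let $t'=t_{k+1}$ if $k+1<N$, and $t'=0$ if $k+1=N$. At time $t'$, properties (a) and (b) hold for stage $k+1$; they are trivial if $k+1=N$. Up to time $t'$, the layers of stage $k$ have moved vertically by at most $\epsilon_k/10$, by Lemma \ref{l:vel}(iii) at level $k+1$. Reflecting $x$ if necessary, we assume that the upper jet of stage $k$ flows to the right. Then that of stage $k+1$ flows to the left.

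We measure lengths in units of $r_k$, time in units of $\tau_k$, and both masses and $\Phi$ in units of $m_kr_k$. We must study the time interval $[t',R^{82}]$, where now $t'\le R^{74}$. Put
\[
K=k^6,\qquad \kappa=k^{-7},\qquad \alpha=\frac{m_{k+1}r_{k+1}^2}{m_kr_k^2}=R^{-81}.
\]
For a top particle of stage $k$, let $\eta=(Y-3)r_k/\epsilon_k$. By Lemma \ref{l:vel},
\begin{equation}\label{ode}
\dot X=K\chi_k(\eta),\qquad \dot\eta=\Phi(X,Y),\qquad |\Phi|\le C_Rk ,
\end{equation}
where the two equations hold up to errors of $L^1_t$ norm at most $\delta$. Note that $\delta$ is smaller than any fixed negative power of $k$.

The top layer of stage $k$ has mass $1$. By the \emph{potential} of a set of particles we mean $G$ applied to the absolute value of the temperature which they carry. We record two bounds, valid in $Q$, for the potential of a part of this layer.
\begin{itemize}
\item[(P1)] If the part lies in a band of width $b$ in the variable $\eta$, its potential is at most $Cb$. This follows from \eqref{G1}.
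\item[(P2)] If the part has mass $M$, its potential is at most $C_R(kM)^{1/2}$. This follows from \eqref{G2} and the Cauchy--Schwarz inequality, since $|\eta|\le C_Rk$.
\end{itemize}

\step1{The history of a top particle.}
At time $t'$, every top particle of stage $k$ has $|\eta|\le1.1$. We say that it is \emph{at rest} until $\eta$ first equals $2-\kappa$. It is then \emph{starting} until $\eta$ first equals $2+\kappa$. It is then \emph{in flight} until the first time at which $\eta=2$ or $X=k^2$. From that time on it has \emph{landed}, and the value of $X$ at that time is its \emph{landing point}.

By \eqref{ode}, no such particle ever moves to the left by more than $\delta$. A flight takes place at speed $K$ and lasts at most $2k^2/K$, and during it $2\le\eta\le2+C_Rk^{-3}$. Likewise the top layer of stage $k+1$ never moves to the right by more than $\delta$, so it remains in $x\le-R^{64}/3$.

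Let $t^*$ be the supremum of the times $t\le R^{82}$ such that the following hold on $[t',t]$.
\begin{enumerate}
\item[(C1)] No particle has landed at a point $\le L$.
\item[(C2)] Every starting particle satisfies $\eta\ge2-2\kappa$ and $|X|\le2$.
\item[(C3)] For $j=k,k+1$, no bottom particle of stage $j$ has descended by more than $3/4$ of $\epsilon_j$ (in the original units) since time $0$. In particular, none has met a jet.
\end{enumerate}

\step2{A lower bound for $\Phi$ before time $t^*$.}
For $j=k,k+1$ we regard $\Phi_j$ as an integral, over the particles, of the difference between the present and initial values of $G(z,\cdot)$.

The particles which have not yet met a jet contribute at most $C_Rk^C\delta$ in absolute value on $Q$. To see this, differentiate along trajectories, and use \eqref{G3} and Lemma \ref{l:vel}(i),(ii). The anchor particles which have met a jet lie, both initially and at present, in bands of width $C_Rkh_k^{17}$. By \eqref{G1} they contribute at most $C_Rkh_k^{17}$. By (P1) and (C2), the particles which are starting or in flight have potential at most $C_Rk^{-3}$. The initial positions of top particles contribute positively. Hence, on $Q$,
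\begin{equation}\label{lower}
\Phi\ge\Pi-G|\theta_{k+1}^{\rm t}|-\Pi^{\rm land}-\sum_{j\ge k+2}|\Phi_j|-C_Rk^{-3}.
\end{equation}
Here $\Pi$ is the potential of the top layer of $\theta^0_{k+1}$ in its initial position, and $\Pi^{\rm land}$ is the potential of the particles that have landed.

Let $D=[-4,4]\times[\frac12,4]$ and $D'=R^{-36}D$. By Lemma \ref{l:green}, $\Pi\ge c\alpha$ on $D$ and $\Pi\ge cR^{-45}$ on $D'$. For $x\ge-4$ and $R^{-36}/2\le y\le4$, \eqref{G1} gives
\begin{equation}\label{far}
G|\theta_{k+1}^{\rm t}|\le\frac{C\alpha}{(R^{64}+|x|)^2},\qquad \sum_{j\ge k+2}|\Phi_j|\le\frac{C\alpha^2}y .
\end{equation}
By (C1), $\Pi^{\rm land}\le CL^{-2}$ on $D\cup D'$. Taking $R$ large and then $k_0$ large, we obtain
\begin{equation}\label{pos}
\Phi\ge c\alpha\quad\text{on }D,\qquad \Phi\ge0\quad\text{on }D'.
\end{equation}

The bottom layers of stages $k$ and $k+1$ lie in $D$ and $D'$. So, in the original units, they descend by at most $\delta\epsilon_k$ during $[t',t^*]$. This improves (C3) and gives (b) up to time $t^*$. By \eqref{pos}, the starting phase of a particle lasts at most $C\kappa/\alpha$. During it, $\eta\ge2-\kappa-\delta$ and $X$ changes by at most $C_RK\kappa+\delta\le1/4$. This improves (C2).

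\step3{A flight can end early only because of particles that have already landed.}
Consider a flight before time $t^*$. It begins with $|X|\le3/2$. Until $X=3$, \eqref{pos} gives $\eta\ge2+\kappa-\delta$, and when $X=3$ we have $\eta\ge2+c\alpha/K$. We now integrate the negative terms of \eqref{lower} along the rest of the flight.

By \eqref{far}, the top layer of stage $k+1$ costs at most $C\alpha R^{-64}/K$. The last term costs at most $C_Rk^{-1}/K$. For $j\ge k+2$, the particles of stage $j$ have horizontal speed at most $K/2$, up to an error of $L^1_t$ norm $\delta$. By \eqref{G1}, their present and initial positions enter $\Phi_j$ through a kernel bounded by $CR^{-36(j-k)}/(1+|x-x'|^2)$. The particle in flight passes each of these positions at relative speed at least $K/2$. So these stages together cost at most $C\alpha^2/K$.

All these losses are much smaller than $c\alpha/K$. Consequently, if a particle in flight has $\eta\le2+2\delta$ at a time $t\le t^*$, then
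\begin{equation}\label{need}
\int\Pi^{\rm land}(s,X(s),Y(s))\,ds\ge\frac{c\alpha}K ,
\end{equation}
where the integral is taken over its flight up to time $t$.

\step4{There is not enough mass to stop a flight before $L$.}
Suppose that $t^*<R^{82}$. Since (C2) and (C3) have been improved, there are particles which land at points $\le L$ at times arbitrarily close to $t^*$. For $1\le n\le k^2/L-2$, let $s_n\le t^*$ be the infimum of the landing times of the particles with landing point $\le nL$. Let $M_n$ be the mass of the particles which land before $t^*$ at a point of $(nL,(n+1)L]$.

By the uniform continuity of the flow, some particle is in flight, or just landing, at time $s_n$, with $\eta\le2+2\delta$ and $X\le nL+\delta$. It satisfies \eqref{need}. Before time $s_n$, all landing points exceed $nL$.

The particles with landing point beyond $(n+1)L$ stay in $x\ge(n+1)L-\delta$. By \eqref{G1} they contribute at most $C/(LK)$ to \eqref{need}, which is negligible because $L^{-1}=R^{-19}\alpha$. The other landed particles have mass at most $M_n$ and stay in $x\ge nL-\delta$. They contribute at most $CM_n/K$ while $X\le nL-1$. By (P2), they contribute at most $C_R(kM_n)^{1/2}/K$ during the rest of the flight.

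It follows that $M_n\ge c_R/k$ for each $n$. Summing over $n$ gives $1\ge\sum M_n\ge c_Rk$, which is false for large $k_0$. Hence $t^*=R^{82}$, and (b) is proved.

Finally, a particle at rest lies in $D$. By \eqref{pos} it starts before time $t'+C/\alpha\le R^{82}/2$. It has therefore landed by time $R^{82}$, and its landing point exceeds $L$. This proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:non}]
We return to the original coordinates. The data of $(\bu^{N,\pm},\theta^{N,\pm})$ converge to $(\bu_0,\theta_0)$ in $H^1\times L^2$. By \eqref{apriori}, the equations and the Arzel\`a--Ascoli theorem, we can find a subsequence along which, for every $T$, the vorticities and temperatures converge in $C_w([0,T];L^2)$ and the velocities converge in $C([0,T];L^2)$. The limits $(\bu^\pm,\theta^\pm)$ are weak solutions in the sense of Definition \ref{d:weak}, and both have data $(\bu_0,\theta_0)$.

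Fix $k\ge k_0$, and suppose that $\theta^+(t_k)=\theta^-(t_k)$. Along a further subsequence, the positions $x_0^{N,\pm}(t_k)$ of the moving frames converge to points $x^\pm$. By Lemma \ref{l:vel}, the band $|y-\frac52r_k|<\frac14r_k$ contains only anchor particles of stage $k$, and these have never met a jet. So the restriction of $\theta^\pm(t_k)$ to this band is supported in $|x-x^\pm|\le2r_k$. It is not zero, since its integral is close to the initial value, which is about $\sqrt2\,m_kr_k$. Hence $|x^+-x^-|\le4r_k$.

Now integrate over the rectangle $|x-x^-|\le3r_k$, $|y-3r_k|\le h_kr_k$. The anchor contributes $O(h_km_kr_k)$. By Lemmas \ref{l:vel} and \ref{l:casc}, for large $N$ the top layer of stage $k$ lies entirely outside this rectangle for $\theta^{N,+}(t_k)$, and entirely inside it for $\theta^{N,-}(t_k)$. The two integrals therefore differ by $(1+O(h_k))m_kr_k$, a contradiction.
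\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{l:green}]
By odd reflection, for $|x-x'|\le\frac12$ and $y'\le\frac14$,
\[
G(z,z')=\frac1{4\pi}\log\Big(1+\frac{4yy'}{d^2}\Big)+yy'H(z,z'),
\]
with $H$ smooth and bounded together with its derivatives. This gives the logarithmic bound in \eqref{G1} and the lower bound. Positivity follows from the maximum principle, and $\int G\,dx'$ is the Green function of the interval $(0,\frac12)$.

For $r/4\le y\le8r$, \eqref{G2} follows directly from \eqref{G1}. For other $y$ we have $d^2\ge|x-x'|^2+r^2/16$, so $G\le Cyr/(|x-x'|^2+r^2)$, and \eqref{G2} follows again.

The $y$-derivative of the logarithmic term is a combination of two Poisson kernels. Its $z'$-gradient has modulus
\[
\frac{y}{\pi d\,|(x,-y)-z'|}\le\frac{Cy}{d(d+r)} .
\]
Integration in $x'$ gives \eqref{G3}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:duh}]
At the horizontal frequency $\zeta\in2\pi\mathbb Z$, the kernel of $G$ is
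\[
\widehat G=\frac{\sinh(|\zeta|y_<)\,\sinh(|\zeta|(\frac12-y_>))}{|\zeta|\sinh(|\zeta|/2)},\qquad y_<=\min(y,y'),\quad y_>=\max(y,y'),
\]
with the limiting value at $\zeta=0$. For $r/2\le y'\le4r$ it follows that
\[
(1+|\zeta|r)\widehat G+r|\partial_{y'}\widehat G|\le Cy\,\psi,\qquad \psi=\begin{cases}1,&y\ge r/4,\\ e^{-|\zeta|r/8},&y<r/4.\end{cases}
\]
Suppose that an operator $B$ has kernel bounded by $yM(\zeta)$ on some range of $y$. By the Cauchy--Schwarz inequality in $\zeta$ and Young's inequality in $t$, on that range
\[
\int_0^{T'}\sup\frac{|\cD Bf|}y\,dt\le A\int_0^T\|Me^{-s\zeta^2}\|_{\ell^2}\,ds .
\]

For \eqref{D1}, take $M=C\zeta^2/(1+|\zeta|r)$. The $\ell^2$ norm is at most $C\min(r^{-1}s^{-3/4},s^{-5/4})$, whose integral is at most $Cr^{-1/2}$. For \eqref{D3}, take $M=C/r$.

For \eqref{D2}, take $M=C|\zeta|\psi/r$. If $y\ge r/4$, the integral is at most $CT^{1/4}/r$, and $y\le C\rho(y)/\lambda$. If $y<r/4$, the $\ell^2$ norm is at most $Cr^{-1}\min(s^{-3/4},(sr)^{-1/2})$, whose integral is at most $CT^{1/4}/(r\lambda)$.
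\end{proof}

\end{document}
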